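\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hd}{\mathcal{H}}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remarks}[section]

\title{On contact manifolds whose fillings have prescribed Symplectic Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Symplectic Homology of one Stein filling of a contact manifold puts no restriction on that of another. Given finitely many Weinstein domains of dimension $2n\geq 4$, we enlarge each of them, without changing its Symplectic Homology or its wrapped Fukaya category, so that all of them have the same contact boundary. If $n\geq 3$ and the original boundaries are almost contactomorphic, the diffeomorphism types are preserved as well.\\
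In particular, the vanishing of Symplectic Homology depends on the exact filling in every dimension $2n\geq4$. For $n\geq 3$ this happens already for two Stein structures on the ball.
\end{abstract}

\section{Introduction}
\subsection{Main results}
Let $(\Sigma,\xi)$ be a closed contact manifold of dimension $2n{-}1$ with an exact filling $W$. Apart from finitely many critical points, the generators of the Symplectic Homology $SH_\ast(W)$ come from closed Reeb orbits on $\Sigma$. The differential, however, counts cylinders in $W$. Whoever uses $SH$ to distinguish contact structures therefore has to control its dependence on the filling.

In many cases this dependence is weak. Seidel and Smith, \cite{Sei} Cor.\ 6.5, showed that $SH$ vanishes for every exact filling of the standard sphere. For asymptotically dynamically convex contact manifolds and topologically simple fillings, Lazarev, \cite{Laz1}, proved that the positive part $SH^+$ does not depend on the filling, and Zhou, \cite{Zhou}, proved the same for the vanishing of $SH$. Fauck, \cite{Fauck}, introduced the larger class of asymptotically finitely generated (a.f.g.) contact structures, for which the rank of $SH_k$ is bounded independently of the filling. All these results use special Reeb dynamics, and they leave the following question.
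\begin{center}
\emph{Does the Symplectic Homology of one exact filling of $(\Sigma,\xi)$ restrict that of the others? If it vanishes for one exact filling, does it vanish for all?}
\end{center}
For non-exact fillings, vanishing does depend on the filling, by Ritter, \cite{Rit}. Contact manifolds with many Stein fillings are also well known, see \cite{OS,Oba,Laz2}, but there the fillings are distinguished by their topology. To our knowledge the question has remained open. We answer it negatively by showing that any finite list of Symplectic Homologies of Weinstein domains is realized by fillings of a single contact manifold.

Throughout, $n\geq2$ and Weinstein domains are considered up to Weinstein homotopy. By \cite{CE}, ``Weinstein'' may thus be replaced by ``Stein''. We write $\W(X)$ for the pretriangulated closure of the wrapped Fukaya category of $X$. Coefficients are taken in a field $\K$, and none of our constructions depends on $\K$.

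\begin{defn}
A Weinstein cobordism $C$, attached to a Weinstein domain $X$, is \textbf{invisible} if the cocore of each of its handles of index $n$ is a zero object of $\W(X\cup C)$, for every field $\K$.
\end{defn}
Subcritical cobordisms are invisible. An invisible cobordism changes neither $\W$ nor the ring $SH$ (see Prop.\ \ref{propInv}).

\begin{theorem}\label{theoMain}
Let $X_1,\dots,X_k$ be arbitrary Weinstein domains of dimension $2n\geq4$. Then there are invisible Weinstein cobordisms $C_i$ such that the domains $W_i=X_i\cup C_i$ all fill the same contact manifold. In particular, for every field,
\[SH_\ast(W_i)\cong SH_\ast(X_i)\quad\text{as rings}\qquad\text{and}\qquad \W(W_i)\simeq\W(X_i).\]
If $n\geq3$ and the boundaries $\partial X_i$ are almost contactomorphic, then the $C_i$ can be chosen smoothly trivial, so that $W_i$ is diffeomorphic to $X_i$.
\end{theorem}

Here, two contact manifolds are almost contactomorphic if some diffeomorphism makes their contact structures formally homotopic, i.e.\ homotopic as almost contact structures.

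\begin{corollary}\label{corVan}
In every dimension $2n{-}1\geq3$ there is a closed contact manifold with two Weinstein fillings $W,W'$ such that $SH_\ast(W)\neq0$ and $SH_\ast(W')=0$. For $n=2$ it can be chosen planar. For $n\geq 3$ it can be chosen to be $S^{2n-1}$, with a contact structure formally homotopic to $\xi_{std}$ and with both fillings diffeomorphic to the ball.
\end{corollary}

The same phenomenon occurs on every Weinstein fillable manifold of dimension at least five.

\begin{corollary}\label{corMany}
Let $(\Sigma,\xi)$, $\dim\Sigma\geq5$, have a Weinstein filling $X$. For every $k$ there is a contact structure on $\Sigma$, formally homotopic to $\xi$, which has $k$ Weinstein fillings that are all diffeomorphic to $X$ and pairwise not Liouville isomorphic. One of them has vanishing Symplectic Homology.
\end{corollary}

It also follows that the a.f.g.\ property cannot be recognized from the Symplectic Homology of a single filling.

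\begin{corollary}\label{corAfg}
Let $X$ be a simply connected Weinstein filling of $(\Sigma,\xi)$, $\dim \Sigma\geq 5$, with $c_1(X)=0$. Then $\xi$ is formally homotopic to a contact structure which has a filling diffeomorphic to $X$ with $SH_\ast=0$, but which is not a.f.g.\ in any degree $j$ with $\rk SH_j(X;\Z_2)=\infty$.
\end{corollary}

The proof of Thm.\ \ref{theoMain} uses the following three results. The first two are known and the third is the new ingredient.

\begin{proposition}[cf.\ \cite{GPS2,Gan,CDGG}]\label{propInv}
If $C$ is invisible on $X$, then $\W(X\cup C)\simeq\W(X)$ and $SH_\ast(X\cup C)\cong SH_\ast(X)$ as rings. If moreover $C'$ is invisible on $X\cup C$, then $C\cup C'$ is invisible on $X$.
\end{proposition}

\begin{theorem}[Lazarev, \cite{Laz2}]\label{theoLaz}
Let $\Sigma_1,\dots,\Sigma_k$ be almost contactomorphic closed contact manifolds of dimension at least five. Then there are smoothly trivial Weinstein cobordisms with negative ends $\Sigma_i$ whose positive ends are all contactomorphic.
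\end{theorem}

Lazarev's cobordisms contain critical handles, which in general change $SH$. The next proposition replaces a critical handle by an invisible cobordism. The replacement alters the contact boundary, but the same alteration is produced by a second invisible cobordism, which can be attached to \emph{any} filling. We write $\Hd_\Lambda$ for the critical handle attached along a parametrized Legendrian sphere $\Lambda$.

\begin{proposition}\label{propSwitch}
Let $\Lambda$ be a parametrized Legendrian sphere in a contact manifold $\Sigma$ of dimension $2n{-}1\geq3$. There are Weinstein cobordisms $T(\Lambda)$ and $N(\Lambda)$ with negative end $\Sigma$, both trivial outside an arbitrarily small neighborhood of $\Lambda$, with the following properties.
\begin{enumerate}
\item[(i)] $T(\Lambda)$ and $N(\Lambda)$ are invisible on every Weinstein filling of $\Sigma$.
\item[(ii)] For a Reeb push-off $\Lambda'$ of $\Lambda$, the positive ends of $N(\Lambda)$ and of $\Hd_\Lambda\cup T(\Lambda')$ are contactomorphic, by a map which is the identity outside a small neighborhood of $\Lambda$.
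\item[(iii)] If $n\geq3$, then relative to $\Sigma$ the cobordism $T(\Lambda)$ is simple homotopy equivalent to $\Sigma$ and the cobordism $N(\Lambda)$ is simple homotopy equivalent to $\Sigma\cup_\Lambda D^n$.
\end{enumerate}
\end{proposition}

\begin{remark}~
\begin{itemize}
\item Property (ii) comes from the identity $b\cdot(ab^{-1})a(ab^{-1})^{-1}=(bab^{-1})\cdot(aba^{-1})$, applied to two Dehn twists. Inequivalent short factorizations of this kind were used by Auroux, \cite{Aur}, to find topologically different Stein fillings in dimension four. Oba, \cite{Oba}, used braid factorizations for the same purpose in higher dimensions.
\item The idea of killing Symplectic Homology by twisting vanishing cycles is due to Maydanskiy--Seidel, \cite{MS}, and Abouzaid--Seidel, \cite{AS}. See also Murphy--Siegel, \cite{MuSi}, and Lazarev--Sylvan, \cite{LS}. These constructions change the contact boundary. What is new in Prop.\ \ref{propSwitch} is that the change can be matched invisibly in all other fillings.
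\item Our method treats finitely many domains at a time, as the resulting contact manifold depends on $X_1,\dots,X_k$.
\end{itemize}
\end{remark}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{theoMain}}}]~\\
We first choose Weinstein fillings $W_1,\dots,W_k$ of one contact manifold such that $W_i$ is obtained from $X_i$ by attaching some Weinstein cobordism. For the first assertion, let every $W_i$ be the boundary connected sum $X_1\natural\cdots\natural X_k$. For the second assertion, take the smoothly trivial cobordisms of Thm.\ \ref{theoLaz}. After ordering the handles by index, we are in the following situation:
\begin{equation}\tag{$\ast$}
\parbox{0.85\textwidth}{\itshape The $W_i$ fill the same contact manifold $\Sigma$. Each $W_i$ is obtained by attaching $r_i$ critical handles along a Legendrian link to a domain $U_i$, and $U_i$ is obtained by attaching an invisible cobordism to $X_i$.}
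\end{equation}
We show how to lower $r_1+\dots+r_k$ by one while keeping $(\ast)$.

Suppose that $r_i>0$. Let $\Lambda\subset\partial U_i$ be one of the $r_i$ attaching spheres and regard its push-off $\Lambda'$ as a sphere in $\partial W_i=\Sigma$. Define
\begin{align*}
W_i'&:=U_i\cup N(\Lambda)\cup(\text{the other $r_i{-}1$ handles}),\\
W_j'&:=W_j\cup T(\Lambda')\qquad\text{for }j\neq i.
\end{align*}
By Prop.\ \ref{propSwitch}(ii), the boundary of $W_i'$ is contactomorphic to that of $W_i\cup T(\Lambda')$. The latter depends only on $(\Sigma,\Lambda')$. Hence $W_1',\dots,W_k'$ fill the same contact manifold.

Let $j\neq i$. Two Legendrian submanifolds of $\Sigma$ are generically disjoint, so after a Legendrian isotopy $\Lambda'$ misses the belt spheres of the $r_j$ handles of $W_j$. It can then be viewed as a sphere in $\partial U_j$ disjoint from the attaching link, and $W_j'$ is obtained by attaching $r_j$ critical handles to $U_j':=U_j\cup T(\Lambda')$. Set $U_i':=U_i\cup N(\Lambda)$. By Prop.\ \ref{propSwitch}(i) and Prop.\ \ref{propInv}, the new domains satisfy $(\ast)$, with $r_i$ lowered by one and the other $r_j$ unchanged.

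After finitely many steps all $r_i$ are zero, so that each $C_i:=\overline{W_i\setminus X_i}$ is invisible. This proves the first assertion.

For the second assertion, the inclusion $\partial X_i\rightarrow \overline{W_i\setminus X_i}$ is a simple homotopy equivalence at the start. By Prop.\ \ref{propSwitch}(iii) it remains one in each step. The cobordism $C_i$ is built from its positive end by handles of index at least $n\geq3$, so the inclusion of that end is an isomorphism on $\pi_1$. By Poincar\'e--Lefschetz duality, $C_i$ is an $h$-cobordism. Its torsion vanishes and its dimension is at least six, so it is a product by the $s$-cobordism theorem.
\end{proof}

\subsection{Structure of the paper}
Section \ref{secWrap} lists the results on wrapped Fukaya categories that we use and deduces Prop.\ \ref{propInv}. It then explains how Lagrangian discs in the fiber of a Lefschetz fibration give relations between the cocores (Lem.\ \ref{lemTest}). Section \ref{secHandle} constructs $T(\Lambda)$ and $N(\Lambda)$ and proves Prop.\ \ref{propSwitch}. Section \ref{secEx} contains an explicit pair of fillings and the proofs of the corollaries.

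\section{Wrapped Fukaya categories and Lefschetz fibrations}\label{secWrap}
\subsection{Setup}\label{secSetup}
We use the partially wrapped Fukaya categories of Ganatra, Pardon and Shende, \cite{GPS1,GPS2}. For a stop $\mathfrak f\subset\partial X$, let $\W(X,\mathfrak f)$ be the category of twisted complexes over the partially wrapped category. It is $\Z_2$-graded, and $\Z$-graded if the canonical bundle of $X$ is trivialized. Morphisms from $L$ to $L'$ are generated by intersection points and by Reeb chords from $L$ to $L'$. A Weinstein hypersurface $F\subset\partial X$, its core and the associated Liouville sector all define the same category $\W(X,F)$.

If $F$ is a Weinstein hypersurface in both $\partial X$ and $\partial X'$, gluing the two sectors gives a Weinstein domain $X\#_FX'$ (see \cite{Avd}, \cite{Eli}). We need the following facts.
\begin{description}
\item[(W1)] (\cite{GPS1,GPS2}) Shrinking a stop and including one sector into another induce exact functors which send each Lagrangian to itself. In particular, there is a functor $\W(X,F)\rightarrow\W(X\#_FX')$. If a cotangent bundle is glued in along a smooth Legendrian stop, the linking discs of the stop are sent to cotangent fibers. For a critical handle, these are copies of the cocore.
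\item[(W2)] (K\"unneth functor, \cite{GPS2} Thm.\ 1.5) For a Weinstein domain $P$ and a finite set $\Theta\subset\partial D^2$ there is a bilinear functor
\[\W(P)\otimes\W(D^2,\Theta)\rightarrow\W(P{\times}D^2,P{\times}\Theta)\]
which sends $(L,\gamma)$ to the product $L\times\gamma$, made cylindrical at infinity.
\item[(W3)] (Wrapping triangle, \cite{GPS2} Thm.\ 1.10) Lagrangians that are isotopic in the complement of the stop are isomorphic. If $L^w$ is obtained from $L$ by a positive isotopy which crosses the stop once, transversally and at a smooth Legendrian point, then there is an exact triangle $L^w\rightarrow L\rightarrow D\rightarrow L^w[1]$, where $D$ is a shift of the linking disc at that point.
\item[(W4)] (Restriction, \cite{GPS2} Sec.\ 11) Let $W$ be obtained by attaching a Weinstein cobordism $C$ to a Weinstein domain $X$. Viterbo restriction identifies $\W(X)$ with the quotient of $\W(W)$ by the critical cocores of $C$. It sends the cocores of $X$, extended to $W$, to the cocores of $X$.
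\item[(W5)] (\cite{Gan} Thm.\ 1.1 with \cite{CDGG} Thm.\ 1.4) For a Weinstein domain $X$ of dimension $2n$, the closed-open map is a ring isomorphism $SH_{n-\ast}(X)\cong HH^\ast(\W(X))$.
\end{description}

\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propInv}}}]~\\
By (W4), restriction is an equivalence $\W(X\cup C)\simeq\W(X)$, and (W5) gives the ring isomorphism. Both respect any $\Z$-grading which is defined on $X\cup C$. If $C'$ is invisible as well, then restriction from $X\cup C\cup C'$ to $X\cup C$ is an equivalence. It sends the cocores of $C$ to zero objects, so these cocores are already zero in $\W(X\cup C\cup C')$.
\end{proof}

\subsection{Lefschetz fibrations}\label{secLef}
Let $\sigma_t$ be the unit speed geodesic flow on $T^\ast S^{n-1}$ minus the zero section, so that $\sigma_t$ is the Reeb flow on the unit cosphere bundle. The positive Dehn twist is
\begin{equation}\label{eqTwist}
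\tau(v)=\sigma_{\pi\chi(|v|)}(v),
\end{equation}
extended over the zero section by the antipodal map. Here $\chi(0)=1$, the function $\chi$ is affine near $0$, and $\chi'<0$ until $\chi$ reaches the value $0$ at a small radius, beyond which it vanishes.

Let $P$ be a Weinstein domain of dimension $2n{-}2$. A \emph{word} is a sequence $w=(V_1,\dots,V_m)$ of parametrized exact Lagrangian spheres in $P$. Choose angles
\[0=\theta_0<\theta_m<\dots<\theta_1<2\pi.\]
Let $\Lambda_i\subset\partial(P{\times}D^2)$ be the Legendrian lift of $V_i$ near the page $P\times\{\theta_i\}$. Attaching handles to $P\times D^2$ along the $\Lambda_i$ gives the total space $|P;w|$ of an abstract Weinstein Lefschetz fibration. We denote the cocores of these handles by $\Delta_1,\dots,\Delta_m$ and call $P_0=P\times\{\theta_0\}$ the base page. The following facts are standard (see \cite{GP} Sec.\ 6, \cite{vK}, and for the last one \cite{GPS2} Cor.\ 1.17).
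\begin{description}
\item[(L1)] The boundary of $|P;w|$ is the contact open book with page $P$ and monodromy $\tau_{V_1}\circ\dots\circ\tau_{V_m}$. If two words have the same monodromy up to compactly supported Hamiltonian isotopy, the boundaries are contactomorphic by a map which is the identity near the binding and the base page.
\item[(L2)] The Hurwitz move $(V_i,V_{i+1})\mapsto(\tau_{V_i}V_{i+1},V_i)$ changes the pair $(|P;w|,P_0)$ by a deformation equivalence, which preserves the cocores $\Delta_j$ with $j\neq i,i{+}1$.
\item[(L3)] The $\Delta_i$ are Lefschetz thimbles and hence exceptional objects of $\W(|P;w|,P_0)$, i.e.\ the endomorphism algebra of each is $\K$.
\end{description}
A trivialization of the canonical bundle of $P$ for which all $V_i$ admit gradings extends to $|P;w|$.

\subsection{Relations between cocores}
The following lemma is a version of the relations used in \cite{MS,AS}. We include a proof, since we need the connecting morphisms to be natural.

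\begin{lemma}\label{lemTest}
Let $Z=|P;w|$. There are exact functors $\Phi_{i,j}:\W(P)\rightarrow\W(Z,P_0)$ for $1\leq i\leq j\leq m$ with the following properties, where $\Phi_i:=\Phi_{i,i}$.
\begin{enumerate}
\item[(1)] For $i\leq l<j$ there are exact triangles, natural in $L\in\W(P)$,
\[\Phi_{l+1,j}(L)[-1]\overset{\delta_L}{\longrightarrow}\Phi_{i,l}(L)\longrightarrow\Phi_{i,j}(L)\longrightarrow\Phi_{l+1,j}(L).\]
\item[(2)] Let $L\subset P$ be a Lagrangian disc with Legendrian boundary which is transverse to $V_i$. Then $\Phi_i(L)\cong M\otimes\Delta_i$ for a complex $M$ of $\K$-vector spaces with basis $L\cap V_i$. In the $\Z$-graded case, the degrees of the basis elements are the Maslov indices of the intersection points, up to a common sign and shift.
\item[(3)] Let $B\subset P$ be an exact Lagrangian sphere with Legendrian lift $B_0$ at the base page. If the disc $L$ is disjoint from $B$, then $\Phi_{1,m}(L)$ becomes zero in $\W(Z,B_0)$.
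\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Theta=\{\theta_0,\dots,\theta_m\}$ and let $\gamma_{i,j}\subset D^2$ be the arc which separates $\theta_i,\dots,\theta_j$ from the other points of $\Theta$. The sector $(Z,P_0)$ is obtained from $(P{\times}D^2,P{\times}\Theta)$ by gluing in $|P;V_i|$ along the page at $\theta_i$ for each $i\geq1$. By (W2) and (W1), the assignment $L\mapsto L\times\gamma_{i,j}$ thus defines an exact functor $\Phi_{i,j}$.

(1) The Reeb flow on $\partial D^2$ runs counterclockwise, so there is a Reeb chord from $\gamma_{l+1,j}$ to $\gamma_{i,l}$ in the complement of $\Theta$. Its cone in $\W(D^2,\Theta)$ is $\gamma_{i,j}$. Applying the bilinear functor to this triangle gives the claim.

(2) Move the first endpoint of $\gamma_{i,i}$ counterclockwise across $\theta_i$. The resulting arc cuts off no point of $\Theta$, so it is a zero object, and so is its product with $L$. During this positive isotopy, the Legendrian lift of $L$ sweeps through the pages near $\theta_i$. It crosses $\Lambda_i$ once for each point of $L\cap V_i$, transversally, and after a small perturbation at distinct times. Apply (W3) in $\W(P{\times}D^2,P_0\sqcup\Lambda_1\sqcup\dots\sqcup\Lambda_m)$ and then (W1). It follows that $\Phi_i(L)$ is an iterated cone of one copy of $\Delta_i$ for each intersection point, shifted according to the Maslov index of that point. By (L3), such an iterated cone has the form $M\otimes\Delta_i$.

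(3) The arc $\gamma_{1,m}$ cuts off the single point $\theta_0$. Move one of its endpoints across $\theta_0$ as in (2). Since $L\cap B=\emptyset$, this isotopy does not meet the stop $B_0$, and it ends at a zero object.
\end{proof}

As $\K$ is a field, $M$ is isomorphic to its cohomology. Hence (2) shows:
\begin{equation}\label{eqSummand}
\parbox{0.85\textwidth}{\itshape A shift of $\Delta_i$ is a direct summand of $\Phi_i(L)$ if $L\cap V_i$ has an odd number of points, or if it consists of two points whose Maslov indices differ by $3$.}
\end{equation}

\section{Replacing a critical handle}\label{secHandle}
In this section we prove Prop.\ \ref{propSwitch}. We describe a fiber $P$ and two words in it with the same monodromy, and we use them to attach handles near $\Lambda$. We then show that the new cocores vanish and determine the homotopy types of the cobordisms.

\subsection{The fiber}\label{secFiber}
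Let $P$ be the plumbing of two disc cotangent bundles of $S^{n-1}$ at two points. We call the zero sections $A$ and $B$ and choose the plumbing so that the two points $p_1,p_2$ of $A\cap B$ have opposite signs. Then
\[P\simeq A\cup B\simeq S^{n-1}\vee S^{n-1}\vee S^1\qquad\text{and}\qquad A\cdot B=0.\]
Let $F\cong D^\ast B$ be a small neighborhood of $B$. It meets $A$ in the two fibers over $p_1$ and $p_2$. Let $A^\circ\cong S^{n-2}\times[0,1]$ be the rest of $A$. Then $P$ is obtained from $F$ by gluing in $T^\ast A^\circ$ along $\partial A^\circ\subset\partial F$, which amounts to attaching one handle of index $1$ and one of index $n{-}1$.

The canonical bundles of $T^\ast A$ and $T^\ast B$ have standard trivializations. When we glue them over the two plumbing regions, we can change the difference of the Maslov indices of $p_1$ and $p_2$ by any even number. As the signs are opposite, this difference is odd, and we fix a trivialization for which it equals $3$. The spheres $A,B$ and their images under compositions of $\tau_A^{\pm1},\tau_B^{\pm1}$ then admit gradings.

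Set $E:=\tau_A\tau_B^{-1}(A)$. All images of $A$ and $B$ carry the induced parametrizations, so that $\tau_{\phi(V)}=\phi\tau_V\phi^{-1}$. Therefore
\begin{equation}\label{eqRel}
\tau_B\,\tau_E=\tau_B\,\tau_A\tau_B^{-1}\tau_A\tau_B\tau_A^{-1}=\big(\tau_B\tau_A\tau_B^{-1}\big)\big(\tau_A\tau_B\tau_A^{-1}\big)=\tau_{\tau_BA}\,\tau_{\tau_AB}.
\end{equation}
Thus the words $(B,E)$ and $(\tau_BA,\tau_AB)$ have the same monodromy. As $A\cdot B=0$, the Picard--Lefschetz formula gives in $H_{n-1}(P;\Z)$
\begin{equation}\label{eqHom}
[E]=\pm[A],\qquad[\tau_BA]=[A],\qquad[\tau_AB]=[B].
\end{equation}

By a \emph{fiber of $A$} we mean a cotangent fiber over a point of $A$ outside the plumbing regions. It is a Lagrangian disc in $P$ with Legendrian boundary, which meets $A$ once and is disjoint from $B$. Fibers of $B$ are defined in the same way. Let $\mathcal K\subset\W(P)$ be the full triangulated subcategory generated by the fibers of $A$.

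\begin{lemma}\label{lemFibers}
Let $K$ be a fiber of $A$ and let $L,L'$ be fibers of $B$ over antipodal points.
\begin{enumerate}
\item[(1)] Each of the intersections $K\cap\tau_AB$ and $L\cap\tau_BA$ is transverse and consists of two points whose Maslov indices differ by $3$.
\item[(2)] In $\W(P)$ there is an exact triangle $Q\overset{\nu}{\longrightarrow}L\longrightarrow\tau_BL'\longrightarrow Q[1]$ with $Q\in\mathcal K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Near $B$, the sphere $A$ consists of the cotangent fibers over $p_1$ and $p_2$. By (\ref{eqTwist}), the part of the fiber over $p_j$ which is moved by $\tau_B$ becomes a section of $T^\ast B$ over $B\setminus\{p_j\}$. This section meets $L$ once and transversally, and the rest of $\tau_BA$ is disjoint from $L$. As $\tau_B$ commutes with rotations of $B$, the Maslov index of this intersection point is determined by that of $p_j$ in the same way for $j=1$ and $j=2$. Hence the two indices differ by $3$. For $K\cap\tau_AB$, exchange the roles of $A$ and $B$.

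(2) As $\sigma_\pi$ maps $L'$ to $L$, the discs
\[L_t:=\big\{\sigma_{(1-t)\pi(\chi(|v|)-1)}(v)\,\big|\,v\in L\big\}\subset F,\qquad t\in[0,1],\]
form an isotopy from $L_0=\tau_BL'$ to $L_1=L$. Their boundaries move along the Reeb flow, so the isotopy is positive. After a small perturbation, it crosses the Legendrian $\partial A^\circ\subset\partial F$ transversally and finitely often. By (W3) we obtain a morphism $L\rightarrow\tau_BL'$ in $\W(F,\partial A^\circ)$ whose cone is an iterated cone of linking discs. The functor $\W(F,\partial A^\circ)\rightarrow\W(P)$ from (W1) sends the linking discs to fibers of $A$.
\end{proof}

\subsection{Attaching a word along a Legendrian sphere}\label{secWord}
Let $W$ be a Weinstein filling of $\Sigma$, or a collar $[0,1]\times\Sigma$ in its symplectization. The parametrization of $\Lambda$ identifies a ribbon of $\Lambda$ with $F$. For a word $w$ in $P$, we also regard $F$ as a hypersurface in the base page of $\partial|P;w|$ and define
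\[W_\Lambda(w):=W\#_F|P;w|.\]
This has the following handle description. The sum $W\#_F(F{\times}D^2)$ is deformation equivalent to $W$, and under this equivalence the other pages of $F\times D^2$ become Reeb translates of the ribbon. The domain $|P;w|$ is obtained from $F\times D^2$ by attaching two subcritical handles, of indices $1$ and $n{-}1$, and one critical handle for each letter of $w$. Hence $W_\Lambda(w)$ is obtained from $W$ by attaching these handles. They form a Weinstein cobordism $C(\Lambda;w)$ with critical cocores $\Delta_1,\dots,\Delta_m$. It does not depend on $W$ and is trivial outside a small neighborhood of $\Lambda$.

For $n=2$ we define
\[T(\Lambda):=C(\Lambda;E)\qquad\text{and}\qquad N(\Lambda):=C(\Lambda;\tau_BA,\tau_AB).\]
For $n\geq3$ we add one more subcritical handle to both. In this case $\pi_1(\partial P)\rightarrow\pi_1(P)\cong\Z$ is surjective. We fix a framed isotropic circle $\ell$ in the binding $\partial P$ which generates $\pi_1(P)$, and we attach a $2$-handle along $\ell$.

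\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propSwitch}(ii)}}]~\\
By (\ref{eqRel}) and (L1), the boundaries of $|P;\tau_BA,\tau_AB|$ and $|P;B,E|$ are contactomorphic by a map which is the identity near $F$ and near the binding. Hence the positive ends of $C(\Lambda;\tau_BA,\tau_AB)$ and $C(\Lambda;B,E)$ are contactomorphic by a map which is the identity away from $\Lambda$ and, for $n\geq3$, near $\ell$.

In $C(\Lambda;B,E)$, the first critical handle is attached along a Reeb translate of $\Lambda$ which lies beyond the lift of $E$ in the Reeb direction. We push it further along the Reeb flow until it leaves the region where the other handles are attached. It can then be attached first. After a Reeb translation of the whole picture, this identifies $C(\Lambda;B,E)$ with $\Hd_\Lambda\cup C(\Lambda';E)$ for a Reeb push-off $\Lambda'$. For $n\geq 3$, we attach the $2$-handle along $\ell$ on both sides.
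\end{proof}

\subsection{Vanishing of the cocores}\label{secVanish}
Let $W$ be a Weinstein filling of $\Sigma$. By (W1) there are exact functors
\[\W(|P;w|,P_0)\longrightarrow\W(|P;w|,F)\longrightarrow\W\big(W_\Lambda(w)\big),\]
where in the last step we reduce the grading modulo $2$. From now on, $\Phi_{i,j}$ denotes the composition of the functor from Lem.\ \ref{lemTest} with these two. The triangles of Lem.\ \ref{lemTest}(1) and the statement (\ref{eqSummand}) are preserved by exact functors. The core of $F$ is $B$ and the fibers of $A$ are disjoint from $B$, so Lem.\ \ref{lemTest}(3) gives
\begin{equation}\label{eqNull}
\Phi_{1,m}(Q)=0\qquad\text{for all }Q\in\mathcal K.
\end{equation}

\begin{lemma}\label{lemT}
The cocore $\Delta_1$ is zero in $\W(W_\Lambda(E))$.
\end{lemma}
\begin{proof}
Let $K$ be a fiber of $A$ which is transverse to $E$. By (\ref{eqHom}), the set $K\cap E$ has an odd number of points. By (\ref{eqSummand}), a shift of $\Delta_1$ is a summand of $\Phi_1(K)$, which is zero by (\ref{eqNull}).
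\end{proof}

For the word $(\tau_BA,\tau_AB)$ this argument is not enough, as a fiber of $A$ meets both letters. We first treat a longer word.

\begin{lemma}\label{lemKey}
The cocore $\Delta_1$ is zero in $\W\big(W_\Lambda(\tau_BA,A,B)\big)$.
\end{lemma}
\begin{proof}
Let $\nu:Q\rightarrow L$ be the morphism from Lem.\ \ref{lemFibers}(2). The naturality in Lem.\ \ref{lemTest}(1) gives a commutative square
\[\begin{array}{ccc}
\Phi_2(Q)[-1]&\overset{\delta_Q}{\longrightarrow}&\Phi_1(Q)\\[3pt]
\big\downarrow&&\phantom{\scriptstyle\Phi_1(\nu)}\big\downarrow{\scriptstyle\Phi_1(\nu)}\\[3pt]
\Phi_2(L)[-1]&\overset{\delta_L}{\longrightarrow}&\Phi_1(L).
\end{array}\]
We make three observations, each using Lem.\ \ref{lemTest}(2) for an empty intersection.
\begin{itemize}
\item The fibers of $A$ are disjoint from the third letter $B$, so $\Phi_3$ vanishes on $\mathcal K$. Together with (\ref{eqNull}) this gives $\Phi_{1,2}(Q)=0$. Hence $\delta_Q$ is an isomorphism.
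\item The cone of $\nu$ is $\tau_BL'$. It is disjoint from the first letter $\tau_BA$, because $L'\cap A=\emptyset$. Hence $\Phi_1(\nu)$ is an isomorphism.
\item The disc $L$ is disjoint from the second letter $A$. Hence $\Phi_2(L)=0$.
\end{itemize}
So the isomorphism $\Phi_1(\nu)\circ\delta_Q$ factors through a zero object, which forces $\Phi_1(L)=0$. By Lem.\ \ref{lemFibers}(1) and (\ref{eqSummand}), a shift of $\Delta_1$ is a summand of $\Phi_1(L)$.
\end{proof}

\begin{lemma}\label{lemN}
Both cocores $\Delta_1,\Delta_2$ are zero in $\W\big(W_\Lambda(\tau_BA,\tau_AB)\big)$.
\end{lemma}
\begin{proof}
A Hurwitz move on the last two letters turns $(\tau_BA,A,B)$ into $(\tau_BA,\tau_AB,A)$. By (L2) and Lem.\ \ref{lemKey}, the cocore $\Delta_1$ is zero in $\W(W_\Lambda(\tau_BA,\tau_AB,A))$. Omitting the handle of the last letter gives the subdomain $W_\Lambda(\tau_BA,\tau_AB)$, and by (W4) the cocore $\Delta_1$ is zero there too.

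Now use the functors $\Phi_{i,j}$ of the word $(\tau_BA,\tau_AB)$ and let $K$ be a fiber of $A$. Since $\Delta_1=0$, we have $\Phi_1(K)=0$. By (\ref{eqNull}) we also have $\Phi_{1,2}(K)=0$. The exact triangle gives $\Phi_2(K)=0$. By Lem.\ \ref{lemFibers}(1) and (\ref{eqSummand}), a shift of $\Delta_2$ is a summand of $\Phi_2(K)$.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propSwitch}(i)}}]~\\
By Lem.\ \ref{lemT} and \ref{lemN}, the cobordisms $C(\Lambda;E)$ and $C(\Lambda;\tau_BA,\tau_AB)$ are invisible on $W$. For $n\geq3$ the additional $2$-handle is subcritical, hence invisible, and Prop.\ \ref{propInv} applies.
\end{proof}

\subsection{The topology of the cobordisms}
\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propSwitch}(iii)}}]~\\
Let $n\geq 3$. For a word $w$, let $G(w)$ be the finite complex obtained from $A\cup B$ by attaching a $2$-cell along $\ell$ and an $n$-cell along each letter of $w$. Relative to $\Sigma$, the cobordism $C(\Lambda;w)$ together with the $2$-handle has the simple homotopy type of $\Sigma\cup_{\Lambda=B}G(w)$.

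The complex $A\cup B\cup_\ell D^2$ is simply connected, and its reduced homology is freely generated by $[A]$ and $[B]$. By (\ref{eqHom}) and Whitehead's theorem, the inclusion $B\rightarrow G(E)$ is a homotopy equivalence and $G(\tau_BA,\tau_AB)$ is contractible. The latter complex is therefore homotopy equivalent, relative to $B$, to a disc $D^n$ with boundary $B$.

All these complexes are simply connected, so both equivalences are simple. By the sum formula for Whitehead torsion, they remain simple after gluing to $\Sigma$ along $B$.
\end{proof}

\section{Examples and applications}\label{secEx}
\subsection{An explicit pair of fillings}\label{secPair}
Let $W=|F;B|$, which is the standard ball, and let $\Lambda$ be the lift of $B$ to the base page. Then $W\cup\Hd_\Lambda=|F;B,B|=D^\ast S^n$ and $W_\Lambda(w)=|P;B,w|$. By (\ref{eqRel}), the two domains
\[|P;B,B,E|\qquad\text{and}\qquad|P;B,\tau_BA,\tau_AB|\]
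fill the same contact manifold. The first one is $D^\ast S^n\cup C(\Lambda';E)$ and the second one is $W\cup C(\Lambda;\tau_BA,\tau_AB)$. Lem.\ \ref{lemT}, Lem.\ \ref{lemN} and Prop.\ \ref{propInv} give for every field
\[SH_\ast\big(|P;B,B,E|\big)\cong SH_\ast(D^\ast S^n)\neq0\qquad\text{and}\qquad SH_\ast\big(|P;B,\tau_BA,\tau_AB|\big)=0.\]
For $n=2$, the page $P$ is a neighborhood of two curves which meet twice with opposite signs. This is a sphere with four holes.

\subsection{Proofs of the corollaries}
We use two known facts for $n\geq3$. First, every Weinstein domain $X$ carries a flexible Weinstein structure $X_{flex}$ in the same homotopy class of almost complex structures (\cite{CE} Thm.\ 13.1), and $SH_\ast(X_{flex})=0$ (see \cite{MuSi}). Second, there are Weinstein structures $Y_1,Y_2,\dots$ on the ball $D^{2n}$ whose rings $SH_\ast(Y_j;\Z_2)$ are non-zero and pairwise non-isomorphic. This is due to McLean, \cite{McL}, for $n\geq4$ and to Abouzaid--Seidel, \cite{AS}, for $n\geq3$.

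Note also that the two ends of a smoothly trivial Weinstein cobordism carry formally homotopic contact structures, since an almost complex structure on the cobordism provides the homotopy.

\begin{proof}[\textnormal{\textbf{Proof of Corollary \ref{corMany}}}]~\\
Let $X_1=X_{flex}$ and $X_{j+1}=X_{flex}\,\natural\, Y_j$ for $1\leq j<k$. These domains are diffeomorphic to $X$ and their boundaries are almost contactomorphic to $(\Sigma,\xi)$. We have $SH_\ast(X_1)=0$, and $SH_\ast(X_{j+1})\cong SH_\ast(Y_j)$ as rings because a $1$-handle is subcritical. Thm.\ \ref{theoMain} yields fillings $W_1,\dots,W_k$ of one contact structure on $\Sigma$, formally homotopic to $\xi$. They are diffeomorphic to $X$ and their rings $SH_\ast(W_i;\Z_2)$ are pairwise non-isomorphic. As this ring is invariant under Liouville isomorphisms, the claim follows.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Corollary \ref{corVan}}}]~\\
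The pair in \ref{secPair} proves the first assertion, and for $n=2$ its boundary is planar. For $n\geq3$, apply Cor.\ \ref{corMany} with $k=2$ to the standard ball. The second filling then has $SH_\ast\neq0$ with $\Z_2$-coefficients.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Corollary \ref{corAfg}}}]~\\
Apply Thm.\ \ref{theoMain} to $X$ and $X_{flex}$. We obtain a contact structure $\xi'$ formally homotopic to $\xi$ with two fillings $W,W'$ diffeomorphic to $X$, where $SH_\ast(W')=0$. The filling $W$ is simply connected with $c_1(W)=0$, and $SH_\ast(W)\cong SH_\ast(X)$ as $\Z$-graded groups. Since $n\geq3$, the boundary $\Sigma$ is simply connected as well. If $\xi'$ is a.f.g.\ in degree $j$, then \cite{Fauck} Prop.\ 1.5 shows that $SH_j(W;\Z_2)$ has finite rank, and hence so does $SH_j(X;\Z_2)$.
\end{proof}

For an example, take for $X$ the disc cotangent bundle of the torus $T^n$ with $\pi_1$ killed by $n$ subcritical $2$-handles, framed so that the standard grading extends. Then $SH_j(X;\Z_2)$ is the $j$-th homology of the free loop space of $T^n$, which has infinite rank for $0\leq j\leq n$.

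\end{document}
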